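\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Beyond the Burgess exponent for composite moduli]
{Character sums over arbitrary intervals: beyond the Burgess exponent $3/16$ for composite moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

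\begin{abstract}
We show that the sum of a non-principal Dirichlet character modulo $q$ over any interval of length $N$ is $\ll N^{1/2}q^{3/16+\eps}(q/P)^{-1/1000}$, where $P$ is the largest prime factor of $q$. Thus Burgess's exponent $3/16$ can be lowered, uniformly in the position of the interval, for every modulus that is not essentially prime. This includes products of two primes of the same size.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Burgess's inequality and composite moduli}
In 1963 Burgess \cite{B63} proved that every non-principal character $\chi$ modulo $q$ satisfies
\begin{equation}\label{eq:B2}
\sum_{M<n\le M+N}\chi(n)\ll_\eps N^{1/2}q^{3/16+\eps},
\end{equation}
uniformly in $M$. The exponent $3/16$ is conjectured to be replaceable by $0$, and lowering it at all is a long-standing problem. We do so whenever $q$ has no prime factor of size $q^{1-o(1)}$.

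\begin{theorem}\label{thm:main}
Let $\chi$ be a non-principal character modulo $q$, and let $P$ be the largest prime factor of $q$. For all $M\in\R$, $N\ge1$ and $\eps>0$ we have
\begin{equation}\label{eq:main}
\sum_{M<n\le M+N}\chi(n)\ll_\eps N^{1/2}q^{3/16+\eps}\Big(\frac qP\Big)^{-1/1000}.
\end{equation}
\end{theorem}

In particular, if $P\le q^{1-\eta}$, then every sum of length $q^{1/2}$ is $O(q^{7/16-\delta})$ for some $\delta=\delta(\eta)>0$. The theorem gains nothing for prime $q$, and that case remains open. It also does not extend the range of $N$ in which some cancellation is known.

Earlier improvements of \eqref{eq:B2} are of three kinds. For prime $q$, the factor $q^\eps$ has been sharpened repeatedly; see \cite{KSY, KPT}. For $M=0$ one can use $L$-functions. The Weyl bound of Petrow and Young \cite{PY} replaces $3/16$ by $11/64$ in that case, and the zero-free half-plane announced in \cite{OAI} gives the bound $N^{7/8}q^\eps$. These arguments do not reach intervals far from the origin, where even the generalized Riemann hypothesis is not known to help.

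Results of the third kind allow any $M$ but require a convenient factorization of $q$. The closest to ours is Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}. For a divisor $r$ of $q$ (say with $q$ square-free, as in \cite{Irving}) it gives
\begin{equation}\label{eq:HB}
\sum_{M<n\le M+N}\chi(n)\ll_\eps N^{1/2}q^\eps\big(r^{1/2}+(q/r)^{1/4}\big)
\end{equation}
for primitive $\chi$. This improves on \eqref{eq:B2} only if $q^{1/4}<r<q^{3/8}$. Stronger estimates are known for smooth moduli and for high prime powers \cite{GR, Chang, Irving, Mil}. None of these results lowers the exponent in \eqref{eq:B2} for $q=p_1p_2$ with primes $p_1\asymp p_2$, or with $p_1\le q^{1/4}$.

\subsection{Moduli with a given factorization}
Theorem \ref{thm:main} combines two estimates. The first gains a power of any small divisor of $q$.

\begin{theorem}\label{thm:divisor}
Let $\chi$ be primitive modulo $q>1$, and let $r$ be any divisor of $q$. For all $M\in\R$, $N\ge1$ and $\eps>0$ we have
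\begin{equation}\label{eq:divisor}
\sum_{M<n\le M+N}\chi(n)\ll_\eps N^{1/2}q^\eps\big(r^{1/2}+q^{3/16}r^{-1/16}\big).
\end{equation}
\end{theorem}

For $r\le q^{1/3}$ the second term dominates. It moves from Burgess's exponent at $r=1$ to the Weyl exponent $1/6$ at $r=q^{1/3}$. We do not assume that $r$ and $q/r$ are coprime.

Apart from the nearly prime moduli, Theorem \ref{thm:divisor} misses only those that are nearly a product of two large primes. These are covered by the second estimate.

\begin{theorem}\label{thm:two}
Let $\chi$ be primitive modulo $q=sp_1p_2$, where $p_2\ge p_1>q^{1/3}$ are primes. For all $M\in\R$, $N\ge1$ and $\eps>0$ we have
\begin{equation}\label{eq:two}
\sum_{M<n\le M+N}\chi(n)\ll_\eps N^{1/2}q^{3/16-1/720+\eps}s^{1/10}.
\end{equation}
\end{theorem}

We have not optimized the constants $1/720$ and $1/1000$.

\subsection{A sketch}
In this informal outline we take $N=q^{1/2}$, write $S$ for the character sum, and ignore factors $q^\eps$. Let $q=rd$. Cauchy's inequality over the residue classes modulo $r$ bounds $|S|^2$ by a second moment along the coset $\{\chi\psi:\psi\md r\}$. The off-diagonal terms involve $\chi(n+rh)\overline\chi(n)$, whose conductor drops to $d$. This device is the basis of \cite{HB}, and it is applied to fourth moments in \cite{PY}. Poisson summation then gives
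\begin{equation}\label{eq:sketch}
\frac{|S|^2}N\ll r+\frac r{\sqrt d}\,\Big|\sum_{h\le N/r}\ \sum_{k\le d/N}e\Big(-\frac{kM}d\Big)\cK(hk)\Big|,
\end{equation}
where $\cK$ is a normalized complete sum modulo $d$. The trivial estimate for the double sum yields \eqref{eq:HB}.

If $r<q^{1/3}$, the second term in \eqref{eq:sketch} is the larger one. We then use classes modulo $ar$, and average over auxiliary primes $a\asymp A$. The diagonal grows to $Ar$, but $\cK(hk)$ becomes $\cK(ahk)$. This produces a bilinear form in $a$ and $hk$, which can be estimated by Cauchy's inequality and completion, as in \cite[Thm.\ 1.17]{FKMprimes}. The outcome is Theorem \ref{thm:divisor}.

If $r>q^{1/3}$, the diagonal is the larger term. We reduce it with an amplifier of length $L$, in the manner of Friedlander and Iwaniec \cite{FI}, and obtain $|S|^2/N\ll r/L+L\sqrt d$. For $r\asymp d$ the best choice is $L=d^{1/4}$, and it returns exactly Burgess's exponent. The off-diagonal terms now have the shape
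\[
\sum_{\ell,\ell'}\sum_h\Big|\sum_k\cK(kh\overline{\ell\ell'})\,e(\beta_{\ell,\ell',h}k)\Big|,
\]
where each of the four variables takes about $d^{1/4}$ values. For prime $d$, Deligne's theorem shows that the inner sum cancels for all but about $d^{1/2}$ values of $z=h\overline{\ell\ell'}$, whatever the phase may be. There are $d^{3/4}$ triples $(\ell,\ell',h)$, so it is enough to show that the non-zero values of $z$ are essentially distinct. The difficulty is that $h$ lies in a short interval whose position depends on $M$, $\ell$ and $\ell'$. Lemma \ref{lem:count} proves what is needed, uniformly in $M$.

\subsection{Sums starting at the origin}
Theorem \ref{thm:main} also improves the exponent $11/64$ of \cite[Thm.\ 1.6]{PY}. We follow the smoothing argument given there.

\begin{corollary}
Let $\chi$ be primitive modulo $q>1$, and let $P$ be the largest prime factor of $q$. For $x\ge1$ we have
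\[
\sum_{n\le x}\chi(n)\ll_\eps x^{1/2}q^{11/64+\eps}(q/P)^{-1/4000}.
\]
\end{corollary}

\begin{proof}
Put $D=(q/P)^{1/1000}$ and $Y=(q^{1/48}/D)^{3/2}\ge1$. Smooth the cutoff monotonically over $[x,x+x/Y]$. By Theorem \ref{thm:main} and partial summation, this changes the sum by $O(1+(x/Y)^{1/2}q^{3/16+\eps}D^{-1})$. At $1/2+it$, the Mellin transform of the smooth cutoff is $\ll x^{1/2}(1+|t|)^{-1}(1+|t|/Y)^{-1}$. The bound $L(1/2+it,\chi)\ll(q(1+|t|))^{1/6+\eps}$ of \cite[Thm.\ 1.1]{PY} therefore shows that the smoothed sum is $O(x^{1/2}(qY)^{1/6+\eps})$. Both quantities are $\ll x^{1/2}q^{11/64+\eps}D^{-1/4}$.
\end{proof}

\subsection{Organization of the paper}
Section \ref{sec:reduction} deduces Theorem \ref{thm:main} from Theorems \ref{thm:divisor} and \ref{thm:two}, and passes to smooth sums. Section \ref{sec:complete} estimates the complete sums that arise. Theorem \ref{thm:divisor} is proved in Section \ref{sec:small}, and Theorem \ref{thm:two} in Sections \ref{sec:count}--\ref{sec:two}.

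\subsection{Notation}
\begin{itemize}
\item We write $e(x)=e^{2\pi ix}$, $e_d(x)=e(x/d)$ and $\widehat w(\xi)=\int_\R w(x)e(-\xi x)\,dx$. The distance from $x$ to $\Z$ is $\|x\|$, and $\overline x$ is an inverse to the modulus at hand.
\item The letter $\eps$ denotes a small positive number that may change from line to line. Implied constants may depend on $\eps$, and we assume that $q$ is large in terms of $\eps$.
\item $\cP(A)$ is the set of primes in $(A,2A]$ not dividing $q$. For $q^\eps\le A\le q$ we have $|\cP(A)|\gg A/\log q$.
\end{itemize}

\section{Preliminary reductions}\label{sec:reduction}

\subsection{Reduction of Theorem \ref{thm:main} to Theorems \ref{thm:divisor} and \ref{thm:two}}
The right side of \eqref{eq:main} increases with both $q$ and $P$. By M\"obius inversion we may therefore assume that $\chi$ is primitive. Let $s$ be the largest divisor of $q$ all of whose prime factors are at most $q^{1/3}$.

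Suppose that $s\ge q^{1/6}$. Then $s$ has a divisor $r\in[q^{1/6},q^{1/3}]$. Indeed, either a prime factor of $s$ lies in this range, or we may multiply prime factors together until the product first reaches $q^{1/6}$. Theorem \ref{thm:divisor} now saves $q^{1/96}$ over \eqref{eq:B2}, which is sufficient.

Suppose that $s<q^{1/6}$. Then $q/s$ is a prime or a product of two primes exceeding $q^{1/3}$. In the first case we apply Theorem \ref{thm:divisor} with $r=s=q/P$. In the second case $q/P\le(qs)^{1/2}$. We take the geometric mean of \eqref{eq:two} and of \eqref{eq:divisor} with $r=s$, with weights $9/25$ and $16/25$. This multiplies the bound \eqref{eq:B2} by
\[
q^{-1/2000}s^{-1/250}\le(qs)^{-1/2000}\le(q/P)^{-1/1000},
\]
and Theorem \ref{thm:main} follows.

\subsection{Smoothing}
From now on $\chi$ is primitive modulo $q>1$. Let $w$ be a real smooth function supported in $[0,1]$ with $w^{(j)}\ll_j1$. For $M\in\R$ and $N\ge1$ put
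\[
W(x)=w\Big(\frac{x-M}N\Big),\qquad S=\sum_nW(n)\chi(n),\qquad V=\frac{|S|^2}N,\qquad\alpha=\frac Mq.
\]
In Theorems \ref{thm:divisor} and \ref{thm:two} we may assume $N\le q$, because complete sums vanish. Take a partition of unity that is dyadic in the distance to the endpoints of the interval. It writes the character sum as $O(\log q)$ sums of the form $S$, of lengths at most $N$, plus $O(1)$. It is thus enough to prove, uniformly in $M$ and $N$, that
\begin{equation}\label{eq:goal1}
V\ll q^\eps\big(r+q^{3/8}r^{-1/8}\big)
\end{equation}
in the setting of Theorem \ref{thm:divisor}, and that
\begin{equation}\label{eq:goal2}
V\ll q^{3/8-1/360+\eps}s^{1/5}
\end{equation}
in the setting of Theorem \ref{thm:two}.

Trivially $V\ll N$. The Gauss sum of $\chi$ has modulus $\sqrt q$, so Poisson summation gives
\begin{equation}\label{eq:dual}
V=\frac1X\Big|\sum_k\overline\chi(k)e(-\alpha k)\widehat w(k/X)\Big|^2,\qquad X=\frac qN.
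\end{equation}
Hence also $V\ll q/N$. Both of our targets exceed $q^{1/3}$, so we assume throughout that
\begin{equation}\label{eq:Nsize}
N\le q^{2/3}.
\end{equation}

We will twice use the inequality
\begin{equation}\label{eq:sup}
\max_{\beta\in\R}\Big|\sum_{1\le k\le K}c_ke(\beta k)\Big|^{2j}\le jK\int_0^1\Big|\sum_{1\le k\le K}c_ke(\beta k)\Big|^{2j}d\beta.
\end{equation}
It follows from Cauchy's inequality and Parseval's identity, since the $j$th power of the sum has at most $jK$ frequencies.

\section{Complete character sums}\label{sec:complete}

\subsection{Conductor dropping}
Fix a factorization $q=rd$ with $d>1$. Write $q=q_1q_2$, where $q_2$ is the largest divisor of $q$ composed of primes dividing $d$. Then $q_1\mid r$, and $\chi=\chi_1\chi_2$ with $\chi_i$ primitive modulo $q_i$. Define
\[
F(x,h)=\chi_2(x+rh)\overline{\chi_2}(x).
\]
This vanishes unless $(x,d)=1$, and then it equals $\chi_2(1+rh\overline x)$. Since $q_2\mid rd$, it depends only on $x$ and $h$ modulo $d$. Put
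\[
\widehat F(k,h)=\sum_{x\md d}F(x,h)e_d(kx).
\]
For $(c,d)=1$ we have
\begin{equation}\label{eq:homog}
F(cx,ch)=F(x,h),\qquad\widehat F(k,ch)=\widehat F(ck,h).
\end{equation}
As $\chi_2$ is primitive, the sum of $F(x,h)$ over $x$ modulo $q_2$ is the Ramanujan sum $c_{q_2}(rh)$. Its absolute value is at most $(q_2,rh)=(q_2/d)(d,h)$. Therefore
\begin{equation}\label{eq:zero}
|\widehat F(0,h)|\le(d,h).
\end{equation}
For a Schwartz function $\Phi$, Poisson summation reads
\begin{equation}\label{eq:Poisson}
\sum_{n\in\Z}\Phi(n)F(n,h)=\frac1d\sum_{k\in\Z}\widehat\Phi(k/d)\widehat F(k,h).
\end{equation}

\subsection{Correlation sums}
For integers $u,h,h'$ let
\[
\cC(u;h,h')=\sum_{x\md d}F(x+u,h)\overline{F(x,h')}.
\]
For $r=1$ these are the complete sums in Burgess's proof of \eqref{eq:B2}. We need a bound that reflects the drop in conductor.

\begin{lemma}\label{lem:corr}
We have $\cC(u;h,h')\ll d^{1/2+\eps}(d,h-h',uh')^{1/2}(d,h+h')^{1/2}$.
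\end{lemma}

\begin{proof}
By the Chinese remainder theorem, $\cC$ is the product over $p^\gamma\,\|\,d$ of the sums
\[
\cC_p=\sum_{x\md{p^\gamma}}\chi_p(f(x)),\qquad
f(x)=\frac{x(x+u+rh)}{(x+u)(x+rh')}=1+r\,\frac{(h-h')x-uh'}{(x+u)(x+rh')}.
\]
Here $\chi_p$ is the $p$-part of $\chi$. Throughout the proof, $x$ is restricted so that the four linear factors of $f$ are prime to $p$. It suffices to prove the local bound with an absolute constant in place of $d^\eps$.

Let $p^c=(p^\gamma,h-h',uh')$. If $c=\gamma$, the trivial bound is enough. Otherwise put $n=\gamma-c\ge1$ and $\rho=v_p(r)+c$. Then $\chi_p$ has conductor $p^{\rho+n}$, and $f=1+p^\rho R$. The reduction of $R$ modulo $p$ is non-zero, vanishes at infinity, and has degree at most $2$. In particular it is non-constant. The summand has period $p^n$, so
\[
\cC_p=p^c\,\Sigma,\qquad\Sigma=\sum_{x\md{p^n}}\chi_p\big(1+p^\rho R(x)\big).
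\]
We claim that $\Sigma\ll p^{n/2}$, except possibly when $n=1$ and $p\mid h+h'$. In the exceptional case $|\Sigma|\le p$, so the claim proves the lemma.

Let $n=1$. We may assume $p>2$. If $\rho\ge1$, then $t\mapsto\chi_p(1+p^\rho t)$ is a non-trivial additive character modulo $p$, and Weil's bound applies. If $\rho=0$, then $f$ is non-constant modulo $p$, and Weil's bound applies provided that $f$ has a simple zero or pole modulo $p$. If it has neither, then $u+rh\equiv0$ and $u\equiv rh'$ modulo $p$. Since $p\nmid r$, this forces $p\mid h+h'$.

Let $n\ge2$, and put $j=\lfloor n/2\rfloor$. The Taylor expansion
\[
R(x+y)=R(x)+R'(x)y+R_2(x)y^2+\cdots
\]
has coefficients in $\Z_p$, so
\[
\frac{f(x+p^{n-j}y)}{f(x)}\equiv1+p^{\rho+n-j}\frac{R'(x)}{f(x)}\,y\pmod{p^{\rho+n}}.
\]
The map $t\mapsto\chi_p(1+p^{\rho+n-j}t)$ is an additive character of exact order $p^j$. Averaging over $y$, we may restrict $\Sigma$ to those $x$ with $R'(x)\equiv0\md{p^j}$.

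For such $x$ the coefficient $R_2(x)$ is a unit, because a non-constant rational function of degree at most $2$ takes no value with multiplicity $3$. These $x$ lie in at most two classes modulo $p$, since the numerator of $R'$ has degree at most $2$ and is non-zero modulo $p$ when $p$ is odd. Moreover
\[
R'(x+y)-R'(x)\in y\big(2R_2(x)+y\Z_p\big).
\]
So if two such $x$ differ by a multiple $y$ of $p$ (of $4$, when $p=2$), then $p^j\mid2y$. Hence only $O(1)$ classes modulo $p^j$ remain.

Each class contributes at most $p^{n-j}$ to $\Sigma$. This proves the claim if $n$ is even or $p=2$. If $p$ is odd and $n=2j+1$, then by Hensel's lemma each class contains some $x_0\in\Z_p$ with $R'(x_0)=0$. As $3j\ge n$, we have
\[
\frac{f(x_0+p^jy)}{f(x_0)}\equiv1+p^{\rho+n-1}\frac{R_2(x_0)}{f(x_0)}\,y^2\pmod{p^{\rho+n}}.
\]
The sum over $y$ modulo $p^{j+1}$ is thus $p^j$ times a quadratic Gauss sum modulo $p$, and it has absolute value $p^{n/2}$.
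\end{proof}

\begin{lemma}\label{lem:meansquare}
Let $A\ge1$, and let $\cA\subset(A,2A]$ be a set of integers prime to $d$. For every integer $g\ge1$ and every $1\le Y\le d$ we have
\[
\sum_{|m|\le Y}\Big|\sum_{a\in\cA}\widehat F(m,ag)\Big|^2\ll d^{1+\eps}\big(AY+gA^2d^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Fix an even Schwartz function $\phi\ge0$ such that $\phi\ge1$ on $[-1,1]$ and $\widehat\phi$ is supported in $[-1,1]$. Insert the weight $\phi(m/Y)$, open the square, and apply Poisson summation in $m$. The left side is at most
\[
Y\sum_{a,a'\in\cA}\ \sum_{|u|\le d/Y}\widehat\phi(uY/d)\,\cC(u;ag,a'g).
\]
The terms with $u=0$ and $a=a'$ contribute $O(AYd)$. For the others, Lemma \ref{lem:corr} gives
\[
\cC(u;ag,a'g)\ll g\,d^{1/2+\eps}\big((d,a-a',u)+(d,a+a')\big).
\]
We bound $(d,a-a',u)$ by $(d,u)$ if $u\ne0$, and by $(d,a-a')$ if $u=0$. Since $\sum_{1\le t\le T}(d,t)\ll Td^\eps$, these terms contribute $O(gA^2d^{3/2+\eps})$.
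\end{proof}

\subsection{A sixth moment to prime modulus}
In this subsection $d=p$ is an odd prime, and we put
\begin{equation}\label{eq:Kdef}
\cK(z)=p^{-1/2}\widehat F(z,1).
\end{equation}
Products of additive translates of $\cK$ are estimated in the appendix to \cite{Irving}. We need dilates.

\begin{lemma}\label{lem:products}
We have $|\cK(z)|\le2$ for all $z$. If $1\le k_1,\dots,k_6<p/2$ and some value occurs exactly once among the $k_i$, then
\[
\sum_{z\in\F_p^\times}\prod_{i=1}^3\cK(k_iz)\overline{\cK(k_{i+3}z)}\ll p^{1/2}.
\]
\end{lemma}

\begin{proof}
The bound for $\cK(0)$ follows from \eqref{eq:zero}, so let $z\ne0$. If $p\mid r$, then $F(x,1)=e_p(c\overline x)$ for $p\nmid x$, with some $c$ prime to $p$. Thus $\cK$ is a normalized Kloosterman sum. The two assertions are then Weil's bound and \cite[Cor.\ 1.6 and Ex.\ 2.3(1)]{FKMproducts}.

Suppose that $p\nmid r$, so that $\chi_2$ is a non-trivial character modulo $p$. Expanding $\chi_2(1+r\overline x)$ into additive characters gives
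\[
\cK(z)=\frac\omega p\sum_{\substack{x_1,x_2,y\in\F_p^\times\\x_1x_2=-rzy}}\overline{\chi_2}(y)\,e_p(x_1+x_2-y),
\]
where $|\omega|=1$ and $\omega$ does not depend on $z$. This is a hypergeometric sum of type $(2,1)$ with characters $(1,1;\chi_2)$. By \cite[Thm.\ 8.4.2]{Katz} it is, up to a constant of modulus one, the trace function of a sheaf $\cH$ on $\mathbb G_m$ with the following properties.
\begin{enumerate}
\item It is lisse of rank $2$, pure of weight $0$, and geometrically irreducible.
\item Its local monodromy at $0$ is a single unipotent Jordan block.
\item Its local monodromy at $\infty$ is the sum of a tame character and a character of Swan conductor $1$.
\end{enumerate}
Property (1) gives $|\cK(z)|\le2$. The identity component of the geometric monodromy group of $\cH$ is semisimple by \cite{Deligne} and non-trivial by (2). Hence it is $\SL_2$.

Let $\cH_k$ be the pullback of $\cH$ under $z\mapsto kz$. By (3) there is some $c\in\overline{\F}_p^{\,\times}$ such that the non-trivial characters of wild inertia at $\infty$ in $\mathrm{End}(\cH_k)$ are those of the Artin--Schreier sheaves attached to $\pm ckz$. Twisting by a sheaf of rank one, or dualizing, does not change $\mathrm{End}(\cH_k)$. So $\cH_{k'}$ is geometrically isomorphic to a twist of $\cH_k$ or of its dual only if $k'\equiv\pm k\md p$. In our range this means $k'=k$.

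The Goursat--Kolchin--Ribet criterion (\cite[Prop.\ 1.8.2]{Katz}, \cite[Lem.\ 2.4]{FKMproducts}) now applies to the direct sum of the $\cH_k$, taken over the distinct values $k$ among the $k_i$. It says that the connected geometric monodromy group of this sum is the full product of the groups $\SL_2$. One factor acts on $\bigotimes_{i\le3}\cH_{k_i}\otimes\cH_{k_{i+3}}^\vee$ through a multiple of its standard representation. This tensor product therefore has no geometric coinvariants, and its $H^2_c$ vanishes. Its rank and Swan conductors are bounded absolutely, so Deligne's theorem \cite{Deligne} (see \cite[Prop.\ 1.1]{FKMproducts}) gives the stated bound.
\end{proof}

\begin{lemma}\label{lem:sixth}
For $1\le K<p/2$ we have
\[
\sum_{z\in\F_p^\times}\max_{\beta\in\R}\Big|\sum_{1\le k\le K}\cK(kz)e(\beta k)\Big|^6\ll pK^4+p^{1/2}K^6.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:sup} with $j=3$ and integrate. There remain at most $K^5$ tuples, those with $k_1+k_2+k_3=k_4+k_5+k_6$. In $O(K^3)$ of them no value occurs exactly once, and for these we bound the sum over $z$ by $O(p)$. For the rest we use Lemma \ref{lem:products}.
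\end{proof}

\section{Moduli with a small divisor}\label{sec:small}
In this section we prove \eqref{eq:goal1}, and hence Theorem \ref{thm:divisor}. Since $V\ll\min(N,q/N)\le q^{1/2}$, we may assume $r\le q^{1/2}$. Let $d=q/r$, and put
\[
A=q^\eps\big(1+d^{1/4}r^{-1/2}\big),\qquad H=\frac N{Ar},\qquad K=\frac{q^\eps d}N,
\]
with the same $\eps$ in $A$ and $K$. Then $HK\le d$.

Let $a\in\cP(A)$. The character $\chi_1$ is constant on each class modulo $ar$. Cauchy's inequality gives
\[
|S|^2\le2Ar\sum_{c\md{ar}}\Big|\sum_{n\equiv c\md{ar}}W(n)\chi_2(n)\Big|^2
=2Ar\sum_{|h|\le H}\sum_nW(n)W(n+arh)F(n,ah).
\]
The term $h=0$ contributes $O(ArN)$. For $h\ne0$, formula \eqref{eq:Poisson} turns the sum over $n$ into
\[
\frac Nd\sum_ke_d(-kM)\,\Omega\Big(\frac{kN}d,\frac{arh}N\Big)\widehat F(k,ah),\qquad
\Omega(\xi,t)=\int_\R w(x)w(x+t)e(-\xi x)\,dx.
\]
Both $\Omega$ and $\partial_t\Omega$ are $O_j((1+|\xi|)^{-j})$ for every $j$, so the terms with $|k|>K$ are negligible. Averaging over $a$, we obtain
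\begin{equation}\label{eq:small1}
V\ll Ar+\frac{q^\eps r}d\sum_{0<|h|\le H}\ \sum_{|k|\le K}\Big|\sum_{a\in\cP(A)}\Omega\Big(\frac{kN}d,\frac{arh}N\Big)\widehat F(k,ah)\Big|.
\end{equation}
By \eqref{eq:zero}, the terms with $k=0$ contribute $\ll q^\eps rAH/d=q^\eps N/d\le q^\eps r$.

For $|h|\le H$, the function $y\mapsto\Omega(kN/d,yrh/N)$ is $O(1)$ and has derivative $O(1/A)$, uniformly in $h$ and $k$. By partial summation, the terms with $k\ne0$ in the double sum in \eqref{eq:small1} are therefore $\ll\max_yT_y$, where
\[
T_y=\sum_{0<|h|\le H}\ \sum_{0<|k|\le K}\Big|\sum_{a\in\cP(A),\ a\le y}\widehat F(k,ah)\Big|.
\]
Write $h=gh_1$, where $g\ge1$ divides a power of $d$ and $(h_1,d)=1$. There are $O(q^\eps)$ possible values of $g$. By \eqref{eq:homog} we have $\widehat F(k,ah)=\widehat F(m,ag)$ with $m=h_1k$. Here $0<|m|\le HK/g$, and each $m$ comes from $O(q^\eps)$ pairs $(h_1,k)$. Cauchy's inequality and Lemma \ref{lem:meansquare} give
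\[
T_y^2\ll q^\eps\max_{g\ge1}\frac{HK}g\,d\Big(\frac{AHK}g+gA^2d^{1/2}\Big)\ll q^\eps\frac{d^2}{Ar}\Big(\frac dr+A^2d^{1/2}\Big).
\]
Inserting this into \eqref{eq:small1}, we find
\[
V\ll q^\eps\big(Ar+(d/A)^{1/2}+(Ar)^{1/2}d^{1/4}\big)\ll q^\eps\big(r+r^{1/2}d^{1/4}+r^{1/4}d^{3/8}\big).
\]
The middle term on the right equals $r^{1/3}(r^{1/4}d^{3/8})^{2/3}$, so it may be omitted. Finally $r^{1/4}d^{3/8}=q^{3/8}r^{-1/8}$, and \eqref{eq:goal1} follows.

\section{A counting problem}\label{sec:count}
Let $p$ be a prime dividing $q$, let $\alpha\in\R$, and let $L,H\ge1$. Consider the triples $(\ell,\ell',h)$ with
\begin{equation}\label{eq:triples}
\ell,\ell'\in\cP(L),\qquad\ell\ne\ell',\qquad h\in\Z,\qquad|h-p\alpha(\ell-\ell')|\le H.
\end{equation}
For $z\in\F_p$, let $\mu(z)$ be the number of these triples with $h\equiv z\ell\ell'\md p$. Clearly
\begin{equation}\label{eq:mu1}
\sum_z\mu(z)\ll L^2H.
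\end{equation}

\begin{lemma}\label{lem:count}
Suppose that $H\le L^2$ and $32L^2H\le p$. Then, uniformly in $\alpha$,
\[
\sum_{z\in\F_p^\times}\mu(z)^2\ll L^\eps\Big(L^3+L^2H+\frac{L^6H}p\Big).
\]
\end{lemma}

Remark. The point $z=0$ has to be excluded, since $\mu(0)$ is about $|\cP(L)|^2$ when $\alpha=0$.

\begin{proof}
We count pairs of triples $(\ell_1,\ell_2,h)$ and $(\ell_3,\ell_4,h')$ that give the same $z\ne0$. In particular $p\nmid h$. Put
\[
m=\ell_1\ell_2,\quad\delta=\ell_1-\ell_2,\quad m'=\ell_3\ell_4,\quad\delta'=\ell_3-\ell_4,\quad Q=\delta m'-\delta'm.
\]
There is an integer $J$ with
\begin{equation}\label{eq:J}
hm'-h'm=pJ.
\end{equation}
By \eqref{eq:triples},
\begin{equation}\label{eq:QJ}
|Q|\le8L^3,\qquad|\alpha Q-J|\le\eta,\qquad\text{where }\eta=\frac{8L^2H}p\le\frac14.
\end{equation}
So the four primes determine $J$. Equation \eqref{eq:J} then determines $h$ modulo $m/(m,m')$, and $h$ determines $h'$. Each quadruple of primes thus gives at most $1+2H(m,m')/L^2$ pairs.

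There are $O(L^2)$ quadruples with $m=m'$, and $O(L^3)$ for which $(m,m')$ is prime. Together they give $O(L^3+L^2H)$ pairs. From now on the four primes are distinct, and each quadruple gives $O(1)$ pairs. Let
\[
\cB=\{(x,y)\in\Z^2:|x|\le8L^3,\ |\alpha x-y|\le2\eta\},
\]
and let $C$ be a large absolute constant.

\emph{Case 1: $|\cB|\le C(LH+L^3\eta)$.} We count the quadruples with $\|\alpha Q\|\le\eta$. We have
\[
Q=\ell_1D-\ell_2\ell_3\ell_4,\qquad D=\ell_3\ell_4-\ell_2(\ell_3-\ell_4).
\]
Here $|D|\le6L^2$, and $D\ne0$ because $\ell_2\nmid D$. Fix $\ell_2,\ell_3,\ell_4$, and subtract the smallest admissible $\ell_1$ from the others. This shows that the number of admissible $\ell_1$ is at most
\[
1+\#\{1\le t\le L:\|\alpha tD\|\le2\eta\}.
\]
For each $t$ counted here, $tD$ is the non-zero first coordinate of a point of $\cB$. By the divisor bound there are $O(L^\eps|\cB|)$ possible pairs $(t,D)$. Moreover
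\[
(\ell_3+\ell_2)(\ell_4-\ell_2)=D-\ell_2^2,
\]
and the left side is non-zero. So $D$ and $\ell_2$ leave $O(L^\eps)$ choices for $(\ell_3,\ell_4)$. The number of quadruples is therefore
\[
\ll L^3+L^{1+\eps}|\cB|\ll L^\eps\big(L^3+L^2H+L^6H/p\big).
\]

\emph{Case 2: $|\cB|>C(LH+L^3\eta)$.} We show that no pair with four distinct primes exists. The set $\cB$ consists of the lattice points of a symmetric parallelogram of area $64L^3\eta$. If they were not collinear, Pick's theorem for their convex hull would give $|\cB|\le128L^3\eta+2$, which is false for large $C$. Hence $\cB$ consists of the multiples $i(Q_0,J_0)$ of a primitive vector, with $|i|\le(|\cB|-1)/2$. We have $Q_0\ne0$ because $2\eta<1$, and
\[
Q_0\ll L^3/|\cB|,\qquad\alpha Q_0-J_0\ll\eta/|\cB|.
\]
By \eqref{eq:QJ} the point $(Q,J)$ lies in $\cB$, so $Q_0J=J_0Q$. Combining this with \eqref{eq:J} gives
\[
(Q_0h-pJ_0\delta)\,m'=(Q_0h'-pJ_0\delta')\,m.
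\]
Since $(m,m')=1$, the integer $Q_0h-pJ_0\delta$ is divisible by $m>L^2$. On the other hand,
\[
Q_0h-pJ_0\delta=Q_0(h-p\alpha\delta)+p\delta(\alpha Q_0-J_0)\ll\frac{L^3H+pL\eta}{|\cB|}\ll\frac{L^2}C.
\]
For large $C$ it follows that $Q_0h=pJ_0\delta$. But $p\nmid h$, and $0<|Q_0|<p$ because $Q_0\ll L^2/C$. This is a contradiction.
\end{proof}

\section{An amplified second moment along a coset}\label{sec:amplified}
In this section $q=rp$ with $p$ an odd prime. We use the notation of Section \ref{sec:complete} with $d=p$.

\begin{proposition}\label{prop:amp}
Suppose that $r\ge p^{1/2}$ and $q^\eps\le L\le N$. Put $H=2LN/r$ and $K=Lp/N$, and suppose that $1\le H\le p$. Then
\begin{equation}\label{eq:amp1}
V\ll q^\eps\Big(\frac rL+Lp^{1/2}\Big).
\end{equation}
If in addition $H\le L^2$, $32L^2H\le p$ and $1\le K\le pq^{-\eps}$, then
\begin{equation}\label{eq:amp2}
V\ll q^\eps\Big(\frac rL+Lp^{1/2}\Delta^{1/6}\Big),\qquad
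\Delta=\Big(\frac1{LH^2}+\frac1{L^2H}+\frac{L^2}{pH}\Big)\Big(\frac p{K^2}+p^{1/2}\Big).
\end{equation}
\end{proposition}

\begin{proof}
We start from
\[
|\cP(L)|\,S=\sum_{\ell\in\cP(L)}\chi(\ell)\sum_nW(n)\chi(n\overline\ell).
\]
Sort the terms by the class of $n\overline\ell$ modulo $r$, which determines $\chi_1(n\overline\ell)$. Apply Cauchy's inequality over these $r$ classes and open the square. This gives
\begin{equation}\label{eq:ampstart}
V\ll\frac{q^\eps r}{NL^2}\sum_{\ell,\ell'\in\cP(L)}\sum_{h\in\Z}|T(\ell,\ell',h)|,\qquad
T(\ell,\ell',h)=\sum_{\ell n-\ell'n'=rh}W(n)W(n')F(\ell'n',h),
\end{equation}
because $\chi_2(\ell n)\overline{\chi_2}(\ell'n')=F(\ell'n',h)$. The support of $W$ forces $|h-p\alpha(\ell-\ell')|\le H$, where $\alpha=M/q$ as before.

First let $\ell=\ell'$. Then $h=\ell h_1$ with $|h_1|\le N/r<p$, and by \eqref{eq:homog}
\[
T(\ell,\ell,h)=\sum_nW(n)W(n+rh_1)F(n,h_1).
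\]
For $h_1=0$ this is $O(N)$. For $h_1\ne0$ it is $O(N/p+p^{1/2})$, by \eqref{eq:Poisson}, \eqref{eq:zero} and the first assertion of Lemma \ref{lem:products}. Since $r\ge p^{1/2}$ and $N\le q$, the sum over $h_1$ is $O(N)$. These terms contribute $O(q^\eps r/L)$ to \eqref{eq:ampstart}.

Now let $\ell\ne\ell'$, so that $(\ell,\ell',h)$ satisfies \eqref{eq:triples}. The solutions of $\ell n-\ell'n'=rh$ are $n=n_0+\ell't$, $n'=n_0'+\ell t$ with $t\in\Z$. In particular $T(\ell,\ell',h)\ll N/L$. For given $\ell,\ell'$ there are $O(1)$ values of $h$ divisible by $p$. These again contribute $O(q^\eps r/L)$.

Suppose that $p\nmid h$, and put $z=h\overline{\ell\ell'}\in\F_p^\times$. By \eqref{eq:homog} we have $F(\ell'n',h)=F(t+n_0'\overline\ell,z)$. With $t_0=(M-n_0)/\ell'$ we may write
\[
W(n_0+\ell't)W(n_0'+\ell t)=w_1\big((t-t_0)L/N\big).
\]
The function $w_1$ depends on the triple, but it is supported in $[0,1]$ and satisfies $w_1^{(j)}\ll_j1$ uniformly. By \eqref{eq:Poisson}, \eqref{eq:homog} and \eqref{eq:Kdef}, there is a real number $\beta$, also depending on the triple, such that
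\[
T(\ell,\ell',h)=\frac N{Lp^{1/2}}\sum_k\widehat{w_1}(k/K)\,e(\beta k)\,\cK(kz).
\]
The term $k=0$ is $O(N/(Lp))$ by \eqref{eq:zero}. As $H\le p$, its total contribution is $O(q^\eps r/L)$. The terms with $|k|>K_1$ are negligible, where $K_1=q^{\eps/2}K$. In the remaining terms we write $\widehat{w_1}(k/K)=\int w_1(y)e(-yk/K)\,dy$, which only changes the linear phase. Altogether
\begin{equation}\label{eq:ampmain}
V\ll q^\eps\Big(\frac rL+\frac r{L^3p^{1/2}}\sum_{z\in\F_p^\times}\mu(z)G(z)\Big),\qquad
G(z)=\sum_\pm\max_{\beta\in\R}\Big|\sum_{1\le k\le K_1}\cK(\pm kz)e(\beta k)\Big|.
\end{equation}

By \eqref{eq:mu1} and $|\cK|\le2$, the sum over $z$ is $O(q^\eps L^2HK)$. Since
\[
\frac r{L^3p^{1/2}}\cdot L^2HK=2Lp^{1/2},
\]
this proves \eqref{eq:amp1}. Under the additional hypotheses we use H\"older's inequality, with all sums taken over $z\in\F_p^\times$:
\[
\sum\mu(z)G(z)\le\Big(\sum\mu(z)\Big)^{2/3}\Big(\sum\mu(z)^2\Big)^{1/6}\Big(\sum G(z)^6\Big)^{1/6}.
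\]
By \eqref{eq:mu1} and Lemmas \ref{lem:count} and \ref{lem:sixth}, the right side is $O(q^\eps L^2HK\Delta^{1/6})$. This proves \eqref{eq:amp2}.
\end{proof}

\begin{corollary}\label{cor:unbalanced}
If $q$ has a prime factor $p$ with $q^{1/2}\le p\le q^{2/3}$, then $V\ll q^{1/2+\eps}p^{-1/4}$.
\end{corollary}

\begin{proof}
Take $L=q^\eps r^{1/2}p^{-1/4}$, so that $q^\eps\le L\le q^{1/8+\eps}$ and $r/L=q^{1/2-\eps}p^{-1/4}$. If $N\le r/L$, the bound $V\ll N$ suffices. Otherwise $L\le N$ and $H\ge1$, while $H\le p$ by \eqref{eq:Nsize}. Now apply \eqref{eq:amp1}.
\end{proof}

\section{Moduli with two large prime factors}\label{sec:two}
We now assume that $q=sp_1p_2$, as in Theorem \ref{thm:two}. Since $s<q^{1/3}$, it is prime to $p_1p_2$.

\subsection{Short and long intervals}
The saving in \eqref{eq:amp2} disappears when $N$ is far from $q^{1/2}$. For short intervals we use instead Burgess's bound $\sum_{M<n\le M+N}\chi(n)\ll N^{2/3}q^{1/9+\eps}$, which holds for every modulus \cite{B86}. By partial summation it gives
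\begin{equation}\label{eq:short}
V\ll N^{1/3}q^{2/9+\eps}.
\end{equation}
For long intervals we apply Burgess's method for partial Gaussian sums \cite{B88} (see also \cite{HBP}) to the dual sum in \eqref{eq:dual}. Transfers of this type under the Fourier transform are studied in \cite{FKMRRS}. We give the details because our modulus is composite.

\begin{lemma}\label{lem:long}
For $q^{1/2}\le N\le q^{2/3}$ we have $V\ll(q/N)^{1/2}q^{1/6+\eps}s^{1/8}$.
\end{lemma}

\begin{proof}
Let $\widetilde S$ be the sum over $k$ in \eqref{eq:dual}, where $q^{1/3}\le X\le q^{1/2}$. Put $B=\lfloor q^{1/6}\rfloor$ and $A=X/B$. Replace $k$ by $k+ab$, and average over $a\in\cP(A)$ and $1\le b\le B$. We may truncate to $|k|\le q^\eps X$ with negligible error. Opening $\widehat w$ as a Fourier integral, we obtain
\[
\widetilde S\ll1+\frac{q^\eps}{AB}\sum_{x\md q}\nu(x)U(x),\qquad
U(x)=\max_{\beta\in\R}\Big|\sum_{1\le b\le B}\chi(x+b)e(\beta b)\Big|.
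\]
Here $\nu(x)$ is the number of pairs $(a,k)$ with $k\equiv ax\md q$. Since $AX\ll q^{5/6}$, a congruence $ka'\equiv k'a\md q$ between two such pairs is an equality. Hence both $\sum\nu(x)$ and $\sum\nu(x)^2$ are $O(q^\eps AX)$.

Let $1\le b_1,\dots,b_8\le B$, with some value occurring exactly once. We claim that
\begin{equation}\label{eq:eight}
\sum_{x\md q}\prod_{i=1}^4\chi(x+b_i)\overline\chi(x+b_{i+4})\ll s(p_1p_2)^{1/2}=(sq)^{1/2}.
\end{equation}
We bound the factor modulo $s$ trivially. Distinct $b_i$ remain distinct modulo $p_1$ and $p_2$, so if $p_1\ne p_2$ the other two factors are handled by Weil's bound. If $p_1=p_2=p$, write $x=x_0+py$ in the factor modulo $p^2$. The sum over $y$ vanishes unless $x_0$ is a zero modulo $p$ of $\sum_{i\le4}\big((x+b_i)^{-1}-(x+b_{i+4})^{-1}\big)$. This rational function is non-zero and has fewer than $8$ zeros. The factor modulo $p^2$ is thus at most $8p$, and \eqref{eq:eight} follows.

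We apply \eqref{eq:sup} with $j=4$, and bound trivially the $O(B^4)$ tuples not covered by \eqref{eq:eight}. This gives
\[
\sum_{x\md q}U(x)^8\ll B\big(qB^4+(sq)^{1/2}B^7\big)\ll(sq)^{1/2}B^8.
\]
By H\"older's inequality,
\[
\widetilde S\ll\frac{q^\eps}{AB}(AX)^{7/8}(sq)^{1/16}B\ll X^{3/4}q^{1/12+\eps}s^{1/16}.
\]
Since $V=|\widetilde S|^2/X$, the lemma follows.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:two}}
Take $p=p_2$ and $r=sp_1$. Then $p<q^{2/3}$, so $r>p^{1/2}$. Write
\[
s=q^\sigma,\qquad p=q^{1/2+y},\qquad N=q^{1/2+v},\qquad\kappa=\frac1{720}-\frac\sigma{10}.
\]
Our goal \eqref{eq:goal2} reads $V\ll q^{3/8-2\kappa+\eps}$. If $\kappa\le0$, this follows from \eqref{eq:goal1} with $r=1$. So let $\kappa>0$, and note that
\begin{equation}\label{eq:relation}
30\kappa+3\sigma=\tfrac1{24}.
\end{equation}
We have $y\ge-\sigma/2$, because $p^2\ge q/s$. The goal follows from Corollary \ref{cor:unbalanced} if $y\ge8\kappa$. It follows from \eqref{eq:short} if $v\le-\frac1{24}-6\kappa$, and from Lemma \ref{lem:long} if $v\ge\frac1{12}+4\kappa+\frac\sigma4$. We may therefore assume that
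\begin{equation}\label{eq:ranges}
-\tfrac\sigma2\le y\le8\kappa,\qquad-\tfrac1{24}-6\kappa\le v\le\tfrac1{12}+4\kappa+\tfrac\sigma4.
\end{equation}

In Proposition \ref{prop:amp} we choose $L=q^{1/8-y+2\kappa}$. Then
\[
H=2q^{1/8+v+2\kappa},\qquad K=q^{1/8-v+2\kappa},\qquad\frac rL=q^{3/8-2\kappa},\qquad Lp^{1/2}=q^{3/8-y/2+2\kappa}.
\]
By \eqref{eq:relation} and \eqref{eq:ranges} we have $q^{1/10}\le L\le N$, $H\ge1$ and $1\le K\le q^{1/5}$. We also have
\[
\frac H{L^2}\le2q^{-1/24+18\kappa+\sigma/4}\le2q^{-1/60},\qquad
\frac{L^2H}p\le2q^{-1/24+10\kappa+7\sigma/4}\le2q^{-1/60}.
\]
So all the hypotheses of Proposition \ref{prop:amp} hold. By \eqref{eq:amp2} it remains to show that $\Delta\ll q^{3y-24\kappa}$.

Multiplying out $\Delta$ gives six terms. Each is $\ll q^{3y-24\kappa-1/8+E}$, with $E$ as in the following table. The last column uses \eqref{eq:ranges}.
\[
\renewcommand{\arraystretch}{1.4}
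\begin{array}{c|c|c}
\text{term of }\Delta&E&\text{upper bound for }E\\\hline
p/(LH^2K^2)&-y+14\kappa&14\kappa+\frac12\sigma\\
p/(L^2HK^2)&v+14\kappa&\frac1{12}+18\kappa+\frac14\sigma\\
L^2/(HK^2)&-5y+v+22\kappa&\frac1{12}+26\kappa+\frac{11}4\sigma\\
p^{1/2}/(LH^2)&-\frac32y-2v+18\kappa&\frac1{12}+30\kappa+\frac34\sigma\\
p^{1/2}/(L^2H)&-\frac12y-v+18\kappa&\frac1{24}+24\kappa+\frac14\sigma\\
L^2/(p^{1/2}H)&-\frac{11}2y-v+26\kappa&\frac1{24}+32\kappa+\frac{11}4\sigma
\end{array}
\]
Every entry in the last column is at most $\frac1{12}+30\kappa+3\sigma$, which equals $\frac18$ by \eqref{eq:relation}. This proves \eqref{eq:goal2}. Theorem \ref{thm:two} follows, and with it Theorem \ref{thm:main}.

\end{document}
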